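\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\bC}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
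\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Ht}{H}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Systems of forms in dense variables]{Szemer\'edi and Green--Tao theorems for systems of forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a system of forms of large Birch rank has the expected order of magnitude of solutions in every dense set of integers, and when it does so in every relatively dense set of primes. In both cases, the criterion is that $(1,\ldots,1)$ be a limit of non-singular solutions over $\R$ and over every $\Q_p$. The forms need not be diagonal or translation-invariant, their degrees may differ, and the linear ones may have any complexity. In particular, a smooth complete intersection of large dimension has points with coordinates in every relatively dense set of primes if and only if it passes through $(1:\cdots:1)$.
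\end{abstract}

\maketitle

\section{Introduction}

By Szemer\'edi's theorem \cite{Sze}, a system of homogeneous linear equations has many solutions in every dense subset of $[N]=\{1,\ldots,N\}$ precisely when $\one=(1,\ldots,1)$ is a solution; see \cite{FGR}. The work of Green and Tao \cite{GT08} extends this to relatively dense sets of primes.

For equations of higher degree, the basic existence theorem is that of Birch \cite{Bir}, which was extended to differing degrees by Schmidt \cite{Sch} and by Browning and Heath-Brown \cite{BHB}. Cook and Magyar \cite{CM} obtained its analogue in prime variables, and this was developed in \cite{Yam,LZ,LX,DY}. These theorems allow arbitrary forms of large rank.

Density theorems have required additional structure. Browning and Prendiville \cite{BP} treated diagonal quadrics, Chow \cite{Cho} treated diagonal equations in dense sets of primes, and Chapman \cite{Cha} treated diagonal systems of a single degree. Beyond diagonal equations one has relied on translation invariance, as in the work of Keil \cite{Kei}, Zhao \cite{Zha} and Pei, Tan, Zhang and Zhao \cite{PTZZ} on quadratic forms.

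Recently, Chow, Prendiville and Vazquez \cite{CPV} handled one diagonal equation together with one linear equation. They proposed that density problems should split into a real factor, $p$-adic factors and a combinatorial factor. We carry out this programme for general systems of large rank, in the integers and in the primes.

\subsection{Systems of forms in dense variables}

Let $F_1,\ldots,F_R\in\Z[x_1,\ldots,x_s]$ be forms whose degrees lie in $[d]$ and have sum $D$. Let $\cV$ be the affine variety that they define, and let $\cV^*$ be the locus in affine space where their Jacobian matrix has rank less than $R$. The \emph{Birch rank} $B(F)$ is the codimension of $\cV^*$, and is infinite if $\cV^*$ is empty. We assume throughout that no difference $x_i-x_j$ with $i\ne j$ is a linear combination of the $F$'s; otherwise one should eliminate a variable.

Write $\bP$ for the set of primes. For $\bS\in\{\N,\bP\}$, put $\bS_N=\bS\cap[N]$.

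\begin{thm}\label{Main}
There exists $B_0=B_0(R,d)$ such that if $B(F)\ge B_0$ and $\bS\in\{\N,\bP\}$ then the following are equivalent.
\begin{enumerate}[(A)]
\item For every place $v$ of $\Q$, the point $\one$ lies in the closure of $\cV(\Q_v)\setminus\cV^*$.
\item For every $\delta>0$, every $N\ge N_0(F,\delta)$, and every $\cA\subseteq\bS_N$ with $|\cA|\ge\delta|\bS_N|$,
\[
|\cA^s\cap\cV|\gg_{F,\delta}|\bS_N|^sN^{-D}.
\]
\end{enumerate}
If they hold, then $|\bS_N^s\cap\cV|\ll|\bS_N|^sN^{-D}$, and only $O(N^{s-D-1})$ points of $[N]^s\cap\cV$ have two equal coordinates.
\end{thm}

Thus a dense set captures a positive proportion of all solutions. Condition (A) holds whenever $\one$ is a non-singular solution. It is stronger than the condition $\one\in\cV$, as the form $\sum_i(x_i-x_1)^2$ shows. For smooth varieties, the criterion is as simple as for linear equations.

\begin{cor}\label{Smooth}
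Suppose that $\cV\cap\cV^*\subseteq\{0\}$ and $s\ge B_0+R$. Then the following are equivalent.
\begin{enumerate}[(i)]
\item The coefficients of each $F_j$ sum to zero.
\item Every subset of $\N$ of positive upper density contains a solution in distinct integers.
\item Every subset of $\bP$ of positive upper relative density contains a solution in distinct primes.
\item Every finite colouring of $\bP$ admits a monochromatic solution in distinct primes.
\end{enumerate}
\end{cor}

The rank hypothesis asks nothing of the linear forms except independence. They may therefore define long arithmetic progressions, in which case the system is beyond the reach of the circle method alone.

\begin{ex}
Fix $k\ge3$, let $n$ be large, and consider
\begin{gather*}
x_i-2x_{i+1}+x_{i+2}=0\qquad(1\le i\le k-2),\\
x_1x_2+x_3x_4+\cdots+x_{2n-1}x_{2n}=nx_{2n+1}^2,\qquad x_1^3+\cdots+x_{2n}^3=2nx_{2n+2}^3.
\end{gather*}
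The Birch rank is at least $2n-k$, and $\one$ is a non-singular solution. Hence every relatively dense set of primes contains a solution with distinct coordinates.
\end{ex}

\begin{remark}
The systems in \cite[Theorem 1.1]{CPV} have Birch rank $s-1$ and satisfy (A), so we recover that theorem for large $s$. However, our $B_0$ arises from a regularisation process, like the threshold in \cite{CM}, and far exceeds the number of variables needed in \cite{CPV} and the other special cases above. We obtain no explicit dependence on $\delta$. The theorems of Szemer\'edi and Green--Tao are cases of Theorem \ref{Main}, but we do not give new proofs of them, since we use the Bergelson--Leibman theorem and the Green--Tao--Ziegler theorem.
\end{remark}

\subsection{A regularity lemma for systems of forms}

For a form $P$ and $I\subseteq[s]$, let $P_I$ be obtained by setting the variables outside $I$ to zero. For disjoint $I$ and $J$, put
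\[
P_{I,J}=P_{I\cup J}-P_I-P_J.
\]
By a \emph{combination} of a family of forms, we mean a non-trivial linear combination of members having the same degree.

\begin{defn}
Let $G=(G_1,\ldots,G_m)$ be integral forms of degrees $k_1,\ldots,k_m\in[d]$, with a given partition $[m]=\cD\sqcup\cH$. We say that $G$ is \emph{$r$-regular on $Y\subseteq[s]$} if:
\begin{enumerate}[(i)]
\item the forms indexed by $\cD$ are diagonal, say $G_j=\sum_ic_{ji}x_i^{k_j}$, and each complex combination of them involves more than $r$ variables from $Y$;
\item the forms indexed by $\cH$ are non-linear, and there are disjoint $I,J\subseteq Y$ such that $B(P_{I,J})>r$ for each complex combination $P$ of them.
\end{enumerate}
\end{defn}

For $\cJ\subseteq[m]$, we write $K_\cJ=\sum_{j\in\cJ}k_j$, and we put $K=K_{[m]}$.

\begin{lem}[Regularity modulo diagonal forms]\label{Reg}
Let $\cF:\N\to\N$, and suppose that $B(F)$ is large in terms of $R,d,\cF$. Then there exist
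\begin{enumerate}[(a)]
\item a partition $[s]=S\sqcup Y$ and a system $G$ as above, with $M=|S|+m\ll_{R,d,\cF}1$,
\item a subspace $\cW\subseteq\Q^S$, cut out by combinations of the linear $F_j$,
\item a set $\cJ\subseteq[m]$, and integer polynomials $\Gamma_1,\ldots,\Gamma_m$ in $u=(u_i)_{i\in S}$ and $t=(t_j)_{j\in\cJ}$,
\end{enumerate}
such that
\begin{enumerate}[(i)]
\item $G$ is $\cF(M)$-regular on $Y$, and the forms indexed by $\cD$ do not involve $x_S$;
\item $\Gamma_j$ is homogeneous of weight $k_j$, where $u_i$ has weight $1$ and $t_l$ has weight $k_l$, and $\Gamma_j=t_j$ for $j\in\cJ$;
\item $\cV$ is defined by the conditions $x_S\in\cW$ and $G(x)=\Gamma(x_S,G_\cJ(x))$;
\item $s-D=\dim\cW+K_\cJ+|Y|-K$.
\end{enumerate}
\end{lem}

\subsection{Methods and organisation}

We prove Lemma \ref{Reg} in \S\ref{S:Reg}. The iteration follows Schmidt \cite{Sch} and Cook--Magyar \cite{CM}. The additional ingredient is that a form far from every diagonal form has a part $P_{I,J}$ of large rank. This is a polynomial counterpart of Karam's theorem on disjoint rank \cite{Kar}, which Gowers and Karam \cite{GK} applied to polynomials over finite fields. Our proof uses a vanishing polynomial of minimal degree, in the manner of Draisma \cite{Dra} and Draisma--Karam \cite{DK}.

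In \S\ref{S:Exp} we prove a restriction estimate for regular systems. It combines Birch's method, Bourgain's large values argument \cite{Bou}, and an enveloping sieve as in \cite{RR,GT06}. In \S\ref{S:Control} we deduce that the weighted number of solutions to $G(u,y)=n$ is almost periodic in $n$, uniformly in $u$.

In \S\ref{S:Compact} we bound this number from below by separating the real, $p$-adic and combinatorial factors, following the outlook of \cite{CPV}. A passage to the limit takes the place of the arithmetic regularity lemma.

It remains to choose the variables $u\in\cW$, which Fourier analysis does not control. They must lie in $\cA$, and also in a region where the other equations are locally soluble. In \S\ref{S:Sampling} we encode an analytic arc through $\one$ as a polynomial progression in the unit group of a truncated polynomial ring. We then map this ring additively and at random to $\Z$. The idea of sampling by means of linear equations in primes is due to Tao--Ziegler \cite{TZ} and Fox--Zhao \cite{FZ}. Such sampling ordinarily loses logarithms in the count, but a linear independence property of our configuration prevents this. We conclude in \S\ref{S:Proof}.

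\subsection*{Notation}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The symbol $\E$ denotes an average, with each variable ranging over $[N]$. Implied constants may depend on the forms under discussion, but not on $N$, which is large. Exponents depend only on the parameters indicated. Empty products equal $1$, so any of $S,Y,\cD,\cH$ may be empty.

If $\bS=\N$, put $\vartheta_0=1$ and $\vartheta=1_{[N]}$. If $\bS=\bP$, put $\vartheta_0=\log N$ and $\vartheta=\vartheta_01_{\bP\cap(\sqrt N,N]}$. In both cases $\E\,\vartheta\to1$.

\section{Regularity modulo diagonal forms}\label{S:Reg}

For a rational form $P$ of degree at least $2$, the \emph{Schmidt rank} $h(P)$ is the least $h$ such that $P$ is a sum of $h$ products of two rational forms of positive degree. Let $h^\flat(P)$ be the minimum of $h(P-P')$ over rational diagonal forms $P'$ of the same degree. Setting a variable to zero lowers $h^\flat$ by at most $1$. As codimension is subadditive for intersections of cones, we have
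\begin{equation}\label{Brules}
B(P+P')\le B(P)+B(P'),\qquad B(P\circ A)\le B(P),\qquad B(P)\le2h(P)
\end{equation}
for forms $P,P'$ of equal degree and any linear map $A$.

\subsection{Off-diagonal rank}

Fix $l\ge2$. We identify an array $T:[t]^l\to\bC$ with a multilinear form in $l$ blocks of $t$ variables. A \emph{generalised minor of size $t$} is a non-zero rational polynomial of the shape
\[
\Phi(T)=\sum_{\sigma_2,\ldots,\sigma_l}c_\sigma\prod_{i\le t}T(i,\sigma_2(i),\ldots,\sigma_l(i)),
\]
where the $\sigma_a$ run over permutations of $[t]$. For $t=0$, this is a non-zero constant.

\begin{lem}\label{Minor}
For each $r\in\N$, some generalised minor vanishes at every array $T$ of the corresponding size with $B(T)\le r$.
\end{lem}

\begin{proof}
The arrays $T'$ on $[r+1]^l$ with $B(T')\le r$ form a Zariski closed cone defined over $\Q$, by semicontinuity of dimension. This cone omits the identity array, which has Birch rank $2r+2$. Hence a non-zero rational form $\Phi_0$, of degree $t$ say, vanishes on it. Choose maps $\pi_a:[t]\to[r+1]$ such that $\prod_{i\le t}T'(\pi_1(i),\ldots,\pi_l(i))$ is a monomial of $\Phi_0$.

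Given $T$ on $[t]^l$ and scalars $z_{a,i}$, put
\[
T'(j_1,\ldots,j_l)=\sum_{\pi_1(i_1)=j_1,\ \ldots,\ \pi_l(i_l)=j_l}z_{1,i_1}\cdots z_{l,i_l}T(i_1,\ldots,i_l).
\]
Let $\Phi(T)$ be the coefficient of $\prod_{a,i}z_{a,i}$ in $\Phi_0(T')$. This has the required shape. It is non-zero, because the coefficient of $\prod_iT(i,\ldots,i)$ in it is a positive multiple of that of the chosen monomial. Finally, if $B(T)\le r$ then $B(T')\le r$ for all $z$, by \eqref{Brules}, and so $\Phi(T)=0$.
\end{proof}

\begin{lem}\label{OffDiag}
For $k\ge2$ and $r\in\N$, there exist $n$ and $C$ with the following property. Let $P$ be a rational form of degree $k$ such that $B(P_{I,J})\le r$ whenever $I,J$ are disjoint and $|I\cup J|\le n$. Then $h^\flat(P)\le C$.
\end{lem}

\begin{proof}
We induct on the largest number $l$ of distinct variables in a monomial of $P$, the case $l\le1$ being trivial. For $l\ge2$, we find $P'$ with $h(P')\ll_{k,r}1$ such that each monomial of $P-P'$ has fewer than $l$ variables. This suffices, since $B((P-P')_{I,J})\le r+6h(P')$.

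Let $\lambda\in\N^l$ have sum $k$. For distinct $i_1,\ldots,i_l$, let $T(i_1,\ldots,i_l)$ be the coefficient of $x_{i_1}^{\lambda_1}\cdots x_{i_l}^{\lambda_l}$ in $P$. The monomials of $P$ with $l$ variables sum to $\sum_\lambda P^\lambda/l!$, where
\[
P^\lambda=\sum_{i_1,\ldots,i_l\text{ distinct}}T(i_1,\ldots,i_l)x_{i_1}^{\lambda_1}\cdots x_{i_l}^{\lambda_l}.
\]
We may therefore treat each $P^\lambda$ separately.

Let $I_1,\ldots,I_l$ be disjoint sets of total size at most $n$, and let $T_0$ be the restriction of $T$ to their product. Put $Q(x)=T_0(w)$, where $w_i=x_i^{\lambda_a}$ for $i\in I_a$. Then $Q$ is the component of $P_{I_1,I_2\cup\cdots\cup I_l}$ of multidegree $\lambda$. By interpolation, it is a linear combination of $(k+1)^l$ rescalings of that form, so $B(Q)\le r_1:=(k+1)^kr$.

Take an irreducible component of $\{\nabla Q=0\}$ of codimension at most $r_1$. At most $r_1$ coordinates vanish identically on it. For every other $i$, the identity $\partial_iQ=\lambda_ax_i^{\lambda_a-1}(\partial_iT_0)(w)$ shows that $(\partial_iT_0)(w)$ vanishes on it. Imposing the remaining equations, and noting that $x\mapsto w$ is a finite map, we obtain $B(T_0)\le2r_1$.

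Take $n$ large. By Lemma \ref{Minor}, there is a generalised minor $\Phi$ of size $t\ll_{k,r}1$ which vanishes on the restriction of $T$ to any $l$ disjoint ordered $t$-sets. Choose such a $\Phi$ with $t$ minimal, so that $t\ge1$. After permuting indices,
\[
\Phi=T(t,\ldots,t)\Phi'+\Phi'',
\]
where $\Phi'$ is a generalised minor of size $t-1$ and $\Phi''$ does not involve the entry $T(t,\ldots,t)$. By minimality, $\Phi'$ is non-zero on some $l$ disjoint ordered $(t-1)$-sets. Let $S_0$ be their union. Append to them distinct indices $i_1,\ldots,i_l\notin S_0$, and solve $\Phi=0$ for the last entry. In each monomial of $\Phi''$, the new indices are shared among at least two factors. Hence
\[
T(i_1,\ldots,i_l)=\sum_{b\le t!^l}U_b((i_a)_{a\in L_b})\,V_b((i_a)_{a\notin L_b})
\]
for some rational-valued functions $U_b,V_b$ and sets $\emptyset\ne L_b\subsetneq[l]$.

Extend $U_b$ and $V_b$ by zero, multiply the right side by $x_{i_1}^{\lambda_1}\cdots x_{i_l}^{\lambda_l}$, and sum over all $i_1,\ldots,i_l\notin S_0$. The resulting form has Schmidt rank at most $t!^l$. It differs from $P^\lambda$ by monomials with fewer than $l$ variables, and by terms involving $S_0$. The latter have total Schmidt rank at most $|S_0|$.
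\end{proof}

\begin{lem}\label{OffDiagSystem}
For $M,r\in\N$, there exists $C(M,d,r)$ with the following property. Consider at most $M$ rational forms, with degrees in $[2,d]$, all of whose rational combinations have $h^\flat>C(M,d,r)$. Then there are disjoint $I,J$ such that $B(P_{I,J})>r$ for every complex combination $P$.
\end{lem}

\begin{proof}
Begin with $I=J=\emptyset$. Let $U_k$ be the complex span of the combinations $P$ of degree $k$ with $B(P_{I,J})\le r$. Every $P\in U_k$ has $B(P_{I,J})\le Mr$. The space $U_k$ is stable under automorphisms of $\bC$, so it has a rational basis.

Suppose that some $U_k$ contains a non-zero rational $P$. Set the variables in $I\cup J$ to zero and apply Lemma \ref{OffDiag} with $Mr$ in place of $r$. This gives disjoint sets $I',J'$ of bounded size, avoiding $I\cup J$, with $B(P_{I',J'})>Mr$. Replace $I,J$ by $I\cup I',J\cup J'$. By \eqref{Brules}, no space $U_{k'}$ grows, and $P$ leaves $U_k$. The process ends within $M$ steps, so a bounded $C(M,d,r)$ suffices for all of them.
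\end{proof}

\subsection{Proof of the regularity lemma}

\begin{proof}[Proof of Lemma \ref{Reg}]
Put $\cF'(M)=\cF(M)+M+C(M,d,\cF(M))$. We maintain a set $S$ and rational forms $G$ such that every $F_j$ lies in $\Q[x_S,G]$. Initially $S=\emptyset$ and $G=F$, with the linear forms in $\cD$ and the others in $\cH$. Terms involving $x_S$ are always deleted from the forms in $\cD$. With $M=|S|+m$, we repeat the following steps for as long as possible.
\begin{itemize}
\item If a rational combination from $\cH$ has $h^\flat\le\cF'(M)$, remove one form occurring in it. Add the diagonal part to $\cD$. Add the factors of lower degree to $\cD$ if they are linear, and to $\cH$ otherwise.
\item If a rational combination from $\cD$ involves at most $\cF'(M)$ variables, remove one form occurring in it, and add those variables to $S$.
\end{itemize}
List the numbers of forms in order of decreasing degree, with $\cH$ before $\cD$ in each degree. Each step decreases this list lexicographically, and increases $M$ by at most $2\cF'(M)$. So the process stops with $M\ll_{R,d,\cF}1$. Assertion (i) follows from Lemma \ref{OffDiagSystem}, applied to the forms $(G_j)_Y$ with $j\in\cH$. For $\cD$, the rational and complex conditions are equivalent by linear algebra.

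Write $F_j=\ell_j(G)+F_j'$, where $\ell_j$ is a linear form in the $G_i$ of degree $\deg F_j$, and $F_j'$ is a weighted homogeneous polynomial in $x_S$ and the $G_i$ of lower degree. In each degree $k\ge2$, the $\ell_j$ are independent. Otherwise a combination of the $F_j$ would lie in the square of the ideal $(x_S,G)$, forcing $B(F)\le M$. In degree $1$, row operations allow us to assume that some $\ell_j$ vanish and the rest are independent. The $F_j$ with $\ell_j=0$ define $\cW$.

Now solve the other equations for equally many of the $G_i$, in order of increasing degree, and let $\cJ$ index the remaining $G_i$. This gives (ii), (iii) and (iv). We clear denominators by rescaling first the $G_j$ with $j\in\cJ$, and then the others.
\end{proof}

\begin{lem}\label{RegFacts}
Let $G$ be $r$-regular on $Y$.
\begin{enumerate}[(i)]
\item For $i\in Y$, the system is $(r-2)$-regular on $Y\setminus\{i\}$.
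\item If $r\ge\ell m$, then each matrix $(c_{ji})_{j\in\cD,\,k_j=k;\ i\in Y}$ contains $\ell$ invertible square blocks of columns, with all blocks for all $k$ pairwise disjoint.
\item If $r\ge3(R+m)$, then the locus in $\bC^s$ where $\partial G/\partial x_Y$ has rank less than $m$ has codimension greater than $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{Brules}. For (ii), choose the blocks greedily, noting that the rows remain independent when any $r$ columns are deleted.

For (iii), fix the variables outside $Y$ and a vector $\lambda\in\bC^m\setminus\{0\}$. Let $k$ be the largest $k_j$ with $\lambda_j\ne0$, and let $P$ be the degree $k$ part of $\lambda\cdot G$ as a polynomial in $x_Y$. If $k=1$, then $\nabla_Y(\lambda\cdot G)$ never vanishes. Otherwise $B(P)>r/3$, because either $P$ is diagonal with more than $r$ terms, or $3B(P)\ge B(P_{I,J})>r$. Intersecting with the hyperplane at infinity, we see that $\nabla_Y(\lambda\cdot G)$ vanishes in codimension greater than $r/3$. Now let $\lambda$ vary over a projective space of dimension $m-1$.
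\end{proof}

\section{Exponential sums}\label{S:Exp}

The \emph{height} of a vector $\alpha$ whose coordinates have weights $k_j$ is
\[
\Ht(\alpha)=\min_{q\in\N}\max\bigl\{q,\ \max_jN^{k_j}\|q\alpha_j\|\bigr\}.
\]
The height of a real polynomial $\psi(n)=\theta_0+\theta_1n+\cdots+\theta_dn^d$ is that of $(\theta_1,\ldots,\theta_d)$, with weights $1,\ldots,d$. In this section, $\psi$ always denotes such a polynomial. We use Weyl's inequality in the form
\begin{equation}\label{Weyl}
\E\,e(\psi(n))\ll\Ht(\psi)^{-c_d},
\end{equation}
where $0<c_d\le1$; see \cite[Proposition 4.3]{GT12a}. Letting $N\to\infty$, we see that if the non-constant coefficients are rational with least common denominator $q$, then the mean over a period is $O(q^{-c_d})$.

\subsection{Birch's inequality}

We need a version with no factor $N^\eps$, so we recall the argument.

\begin{lem}\label{Birch}
Let $P_1,\ldots,P_m$ be integral forms of degree $k\ge2$ in $n$ variables, with Birch rank at least $b\ge1$. Let $X\ge1$ and $0<\delta\le1$. Suppose that $|\sum_xe(\alpha\cdot P(x)+P'(x))|\ge\delta X^n$, where $\deg P'<k$ and $x$ runs over a box with sides at most $X$. Then there exist $q\le Q\ll\delta^{-2^kkm/b}$ with $\|q\alpha_j\|\le QX^{-k}$ for all $j$.
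\end{lem}

\begin{proof}
Let $\Psi_{ji}(z)$, for $z=(z_1,\ldots,z_{k-1})$, be the multilinear forms obtained by polarising $\partial_iP_j$, and put $\theta_i(z)=\sum_j\alpha_j\Psi_{ji}(z)$. Weyl differencing \cite[\S2]{Bir} gives
\[
\delta^{2^{k-1}}X^{(k-1)n}\ll\sum_{|z|\le X}\prod_{i\le n}\min\{1,(X\|\theta_i(z)\|)^{-1}\}.
\]
We may discard the terms in which some $X\|\theta_i\|$ exceeds a large multiple of $\delta^{-2^{k-1}}$. Fix $z_2,\ldots,z_{k-1}$. By linearity in $z_1$, the vector $\theta(z)$ visits any cube of side $1/(2X)$ at most $O(1)$ times as often as it satisfies $\max_i\|\theta_i\|<1/X$. Summing over cubes costs a factor $O(\log^n(2/\delta))$. So $\gg\delta^{2^k}X^{(k-1)n}$ vectors $z$ satisfy the last inequality.

For $1\le Z\le X$, the shrinking lemma \cite[Lemmas 2.3 and 2.4]{Bir} now yields $\gg\delta^{2^k}Z^{(k-1)n}$ vectors $|z|\le Z$ with $\max_i\|\theta_i(z)\|\le Z^{k-1}X^{-k}$. The matrix $(\Psi_{ji}(z))$ has rank less than $m$ for only $O(Z^{(k-1)n-b})$ of them \cite[\S3]{Bir}. Take $Z$ to be a large multiple of $\delta^{-2^k/b}$; if this exceeds $X$ then the lemma is trivial. Some $z$ then provides a non-zero $m\times m$ minor $\pm q$, and Cramer's rule gives the result with $Q\ll Z^{km}$.
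\end{proof}

\begin{lem}\label{Differing}
Let $P_1(x,w),\ldots,P_m(x,w)$ be integral forms of degrees $k_j\in[2,d]$. Suppose that, in each degree, the forms $P_j(x,0)$ have Birch rank at least $b\ge1$. Then, uniformly for integer vectors $|w|\le N$,
\[
\E_x\,e(\alpha\cdot P(x,w))\ll\Ht(\alpha)^{-b/C},\qquad C=C(m,d).
\]
\end{lem}

\begin{proof}
Let $\delta>0$ be the modulus of the average. We descend through the degrees $k=d,\ldots,2$. Suppose that $q\le Q$ and $\|q\alpha_j\|\le QN^{-k_j}$ whenever $k_j>k$, where initially $q=Q=1$. We may assume that $Q^2\le N$, since otherwise $\Ht(\alpha)\le Q^{2d}$.

Split the range into pieces $x=x_0+qx'$, with $x'$ in a box of side at most $X=N/(qQ)$. On each piece, the forms of degree exceeding $k$ contribute a smooth factor whose derivatives of order $i$ in $x'$ are $O_i(X^{-i})$. Remove this factor by partial summation on a piece where the sum is $\gg\delta X^n$, where $n$ is the number of variables $x$. Lemma \ref{Birch} gives $q'\le Q'\ll\delta^{-2^kkm/b}$ with $\|q'q^k\alpha_j\|\le Q'X^{-k}$ whenever $k_j=k$. We continue with $q'q^k$ and $Q'Q^{2k}$ in place of $q$ and $Q$. At the end, $\Ht(\alpha)\ll\delta^{-C/b}$.
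\end{proof}

\subsection{A majorant}

\begin{lem}\label{Sieve}
Let $\bS=\bP$, let $W$ be squarefree, and let $z$ be the least prime not dividing $W$. There exists $\nu_W:[N]\to[0,\infty)$ such that, uniformly in $W$ and for some $c=c(d)>0$,
\[
\vartheta\ll\frac W{\varphi(W)}\nu_W,\qquad\E\,(\nu_W-1)e(\psi)\ll N^{-c}+\max\{z,\Ht(\psi)\}^{-c}.
\]
Moreover, this average is $o(1)$ if $\psi(n)=an/q_0+\xi n/N$, where $a,q_0,\xi$ are fixed and every prime factor of $q_0$ divides $W$.
\end{lem}

\begin{proof}
Let $Z$ be a sufficiently small power of $N$. Below, $q$ is squarefree and coprime to $W$, and $\mathfrak c_q$ is Ramanujan's sum. Put
\[
\nu_W=\frac1{\mathcal L}\Bigl(\sum_{q\le Z}\frac{\mu(q)}{\varphi(q)}\mathfrak c_q\Bigr)^2,\qquad\mathcal L=\sum_{q\le Z}\frac1{\varphi(q)}\ge\frac{\varphi(W)}W\log Z.
\]
Then $\nu_W=\mathcal L$ at primes exceeding $Z$, which gives the first bound. Expanding with $\mathfrak c_p^2=(p-1)+(p-2)\mathfrak c_p$ yields
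\[
\nu_W-1=\sum_{1<q\le Z^2}w_q\mathfrak c_q,\qquad|w_q|\le3^{\omega(q)}/\varphi(q).
\]
In particular $\sum|w_q|\varphi(q)\ll Z^3$, and the last assertion follows by summing geometric progressions.

For the second bound, we may suppose that the average exceeds $1/Z$ in modulus. By \eqref{Weyl}, and ignoring the constant term, we can write $\psi=\psi_1+\psi_2$. Here $\psi_1$ is rational with least common denominator $r\ll Z^{O_d(1)}$, and the coefficient of $n^k$ in $\psi_2$ is $O(Z^{O_d(1)}N^{-k})$. Splitting $[N]$ into intervals of length $qr$ gives
\[
\E\,(\nu_W-1)e(\psi)=\sum_{q>1}w_q\sigma_q\,\E\,e(\psi_2)+O(1/Z),
\]
where $\sigma_q$ is the mean of $\mathfrak c_qe(\psi_1)$ over a period.

Translating by $r$ shows that $\sigma_q=0$ unless $q\mid r$. In that case $\sigma_q\ll\varphi(q)(r/q)^{-c_d}$ by \eqref{Weyl}, and $|\sigma_q|\le\varphi(q)^{1/2}$ by Cauchy--Schwarz. Thus $\sigma_q\ll\varphi(q)r^{-2c}$ for some $c>0$, and the divisor bound gives $\sum_{q>1}|w_q\sigma_q|\ll r^{-c}$. This sum vanishes unless $r\ge z$. To finish, apply \eqref{Weyl} to $\psi_2$ and note that $\Ht(\psi)\le r\Ht(\psi_2)$.
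\end{proof}

Consequently, for either choice of $\bS$ and any $\eta\in(0,1/2]$, there exists $\nu\ge0$ with
\begin{equation}\label{Majorant}
\vartheta\ll\log(1/\eta)\,\nu,\qquad\sup_\psi|\E\,(\nu-1)e(\psi)|\le\eta.
\end{equation}
Indeed, if $\bS=\N$ or $\eta\le N^{-c/2}$, take $\nu=1$. Otherwise take $\nu=\nu_W$, where $W$ is the product of the primes up to a large multiple of $\eta^{-1/c}$.

\subsection{Restriction}

For $|f|\le\vartheta$, $k\in[d]$ and $\theta\in\T$, let $f^{*k}(\theta)$ be the supremum of $|\E\,fe(\psi)|$ over those $\psi$ whose coefficient of $n^k$ is $\theta$.

\begin{lem}[Large values]\label{Large}
For $0<\delta\le1$, the set $\{f^{*k}>\delta\}$ is covered by $O(\delta^{-C_d})$ arcs of length $N^{-k}$. In particular, $\int_\T(f^{*k})^a\ll N^{-k}$ for any fixed $a>C_d$.
\end{lem}

\begin{proof}
Let $\psi_1,\ldots,\psi_l$ have $N^{-k}$-separated coefficients of $n^k$, and satisfy $|\E\,fe(\psi_i)|>\delta$. By Cauchy--Schwarz and \eqref{Majorant},
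\[
\delta^2l^2\ll\log(1/\eta)\Bigl(\eta l^2+\#\{(i,j):|\E\,e(\psi_i-\psi_j)|>\eta\}\Bigr).
\]
By \eqref{Weyl}, each pair counted has $\Ht(\psi_i-\psi_j)\le Q$, where $Q\ll\eta^{-1/c_d}$. By separation, there are $O(Q^2l)$ such pairs. Taking $\eta$ to be a small multiple of $\delta^3$ gives $l\ll\delta^{-C_d}$. The integral bound follows by dyadic summation, as $f^{*k}\ll1$.
\end{proof}

\begin{prop}\label{Restriction}
Let $A\ge1$, and let $G$ be $r$-regular on $Y$, where $r$ is large in terms of $m,d,A$. Fix values in $[N]$ for the variables outside $Y$. For $|f|\le\vartheta$, put
\[
E(\alpha,\beta)=\E_{x_Y}\,e(\alpha\cdot G_\cH(x)+\beta\cdot G_\cD(x))\prod_{i\in Y}f(x_i).
\]
Then, uniformly in $f$ and in the fixed variables,
\[
E(\alpha,\beta)\ll\Ht(\alpha)^{-A},\qquad\int_{\T^m}|E(\alpha,\beta)|^{3/4}\dd\alpha\dd\beta\ll N^{-K}.
\]
\end{prop}

\begin{proof}
Let $I,J$ be as in the definition of regularity. Absorb the diagonal phases into the weights, and fix the variables outside $I\cup J$. Take $\nu$ from \eqref{Majorant}, with $\eta=\Ht(\alpha)^{-8A}/2$. Two applications of Cauchy--Schwarz bound the fourth power of the remaining average by $O(\log^{4s}(1/\eta))$ times the average of $e(\alpha\cdot\Box G_\cH)$, with weight $\nu$ on each variable. Here
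\[
\Box G_j=G_j(x_I,x_J)-G_j(x_I,x_J')-G_j(x_I',x_J)+G_j(x_I',x_J').
\]
Replacing the weights by $1$, one at a time, costs $O(\eta)$. On setting all variables other than $x_I,x_J$ to zero, $\Box G_j$ becomes $(G_j)_{I,J}$. In each degree, these forms have Birch rank greater than $r-m$. Lemma \ref{Differing} now gives the first bound.

Fix an integer $\ell>2C_d$, and let $Y_0$ be the union of the blocks in Lemma \ref{RegFacts}(ii). Put $n=|Y_0|\le\ell m$, and let $k(i)$ be the degree to which the block containing $i$ belongs.

Suppose that $\Ht(\alpha)\le Q$, with associated denominator $q$. As a function of $x_{Y_0}$, the phase $e(\alpha\cdot G_\cH)$ is the product of a $q$-periodic function and a smooth function of $x_{Y_0}/N$ whose derivatives of order $j$ are $O_j(Q^j)$. Insert a smooth cutoff and expand both in Fourier series. The frequencies are $a/q+\xi/(2N)$, with $a\in[q]^n$ and $\xi\in\Z^n$. The coefficients are $O((Q/(1+|\xi|))^{2n+2})$, uniformly in the other variables. Hence
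\[
E(\alpha,\beta)\ll\sum_{a,\xi}\Bigl(\frac Q{1+|\xi|}\Bigr)^{2n+2}\prod_{i\in Y_0}f_{i,a,\xi}^{*k(i)}\Bigl(\sum_{j\in\cD,\ k_j=k(i)}c_{ji}\beta_j\Bigr),
\]
where $f_{i,a,\xi}$ is $f$ twisted by a linear phase.

Take square roots termwise and integrate over $\beta$. The integral factorises over the degrees. In each degree, apply H\"older's inequality across the $\ell$ blocks. A non-singular integer matrix preserves Haar measure on a torus, so Lemma \ref{Large} with exponent $\ell/2$ gives
\[
\int|E(\alpha,\beta)|^{1/2}\dd\beta\ll Q^{2n+1}N^{-K_\cD}.
\]
The set $\{\Ht(\alpha)\le Q\}$ has measure $O(Q^{m+1}N^{-K_\cH})$. We may assume that $A\ge4(2n+m+3)$. The second bound follows on applying the first to $|E|^{1/4}$ and summing over dyadic ranges of $\Ht(\alpha)$.
\end{proof}

\section{Configuration control}\label{S:Control}

From now on, we fix the output of Lemma \ref{Reg}. We choose $\cF$, in terms of $R$ and $d$, so that $G$ is sufficiently regular for every application below, even after two indices are removed from $Y$. We take $B_0$ large enough for that lemma, and larger than $Rd+2$.

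Put $\cU=\cW\times\Q^Y$. By our standing assumption, the coordinates $x_1,\ldots,x_s$ are distinct linear forms on $\cU$.

For $0\le f\le\vartheta$, $u\in[N]^S$ and $n\in\Z^m$, define
\[
\cR(u,n)=N^K\,\E_{y\in[N]^Y}1_{G(u,y)=n}\prod_{i\in Y}f(y_i).
\]
Lemma \ref{Reg} gives
\begin{equation}\label{Count}
T(f):=\sum_{x\in[N]^s\cap\cV}\prod_{i\le s}f(x_i)=N^{|Y|-K}\sum_{u\in[N]^S\cap\cW}\prod_{i\in S}f(u_i)\sum_{t\in\Z^\cJ}\cR(u,\Gamma(u,t)).
\end{equation}
Only $O(N^{K_\cJ})$ values of $t$ contribute. By orthogonality and Proposition \ref{Restriction}, we have $\cR\ll1$.

\begin{lem}[Almost periodicity]\label{Periodic}
For $\eps>0$, there exists $C\in\N$ with the following property. For each $N$ and $f$, there are $\theta_1,\ldots,\theta_C\in\R$ such that
\[
|\cR(u,n+z)-\cR(u,n)|\le\eps
\]
for all $u$ and $n$, whenever $z\in\Z^m$ satisfies
\[
C!\mid z_j,\quad|z_j|\le N^{k_j}/C\quad(j\in[m]),\qquad\|\theta_lz_j\|\le1/C\quad(j\in\cD,\ l\le C).
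\]
\end{lem}

\begin{proof}
Write $E_u$ for the sum in Proposition \ref{Restriction} with $x_S=u$. The difference is at most
\[
N^K\int_{\T^m}|E_u(\alpha,\beta)|\,|e(\alpha\cdot z_\cH+\beta\cdot z_\cD)-1|\dd\alpha\dd\beta.
\]
The region $|E_u|\le\eta$ contributes $O(\eta^{1/4})$, and we fix $\eta$ so that this is at most $\eps/2$.

Suppose that $|E_u(\alpha,\beta)|>\eta$. Then $\Ht(\alpha)\ll_\eta1$. For each $i\in Y$, we can fix the other variables so that the average over $x_i$ is $\gg\eta$. The coefficient of $x_i^k$ in $\alpha\cdot G_\cH$ is then within $O_\eta(N^{-k})$ of a rational with denominator $O_\eta(1)$. By Lemma \ref{Large}, the number $\sum_{j\in\cD,\,k_j=k}c_{ji}\beta_j$ lies in a union of $O_\eta(1)$ arcs of length $N^{-k}$, and these arcs do not depend on $u$. Inverting a block, we obtain the same conclusion for each $\beta_j$.

Let the $\theta_l$ include the centres of these last arcs, and take $C$ large. Then the second factor of the integrand is as small as we please on $\{|E_u|>\eta\}$. This suffices, because $N^K\int|E_u|\ll1$.
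\end{proof}

Put $X_\infty=[0,1]$. Let $X_p=\Z_p$ if $\bS=\N$, and $X_p=\Z_p^\times$ if $\bS=\bP$. Each carries its uniform probability measure.

\begin{lem}[Large primes]\label{Tail}
There exists $p_0$ with the following property. Suppose that every prime factor of $q$ exceeds $p_0$. Fix $i\in Y$ and residues $u,y_i,n$ modulo $q$. Choose the other coordinates of $y$ independently and uniformly from $\prod_{p\mid q}X_p$. Then
\[
1/2\le q^m\Pr(G(u,y)\equiv n\bmod q)\le2.
\]
\end{lem}

\begin{proof}
By the Chinese remainder theorem, it suffices to obtain $1+O(p^{-2})$ for powers of a large prime $p$. By orthogonality, it is enough to show that the mean of $e(a\cdot G(u,y)/q)$ is $O(q^{-m-2})$ whenever $q>1$ is a power of $p$ and $p\nmid a$.

Let $q_1$ be the least common denominator of $a_\cH/q$, and write $c=c_d$. If $q_1\ge q^{c/2}$, apply the first bound of Proposition \ref{Restriction} for the integers, with $f=1_{X_p}$, and let $N\to\infty$ through multiples of $q$.

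Otherwise $p\nmid a_\cD$. Take $\ell\ge2(m+2)/c$ blocks in each degree, avoiding $i$. They are invertible modulo $p$. Hence, for at least $\ell$ indices $i'$, the polynomial $\psi_{i'}(y)=q^{-1}\sum_{j\in\cD}a_jc_{ji'}y^{k_j}$ has least common denominator $q$. Detecting congruences by additive characters, we find that $e(\psi_{i'})$ has sum $O(q^{1-c})$ over any class in $\Z/q\Z$ modulo a proper divisor of $q$.

Condition on $y$ modulo $q_1$. The mean then factorises over the variables, and each of these $\ell$ factors is $O(q_1q^{-c})=O(q^{-c/2})$. When $q_1=1$ we may need to omit the multiples of $p$, but they too contribute $O(q^{1-c})$, trivially so if $q=p$.
\end{proof}

\section{The local and combinatorial factors}\label{S:Compact}

Fix $\delta>0$, an infinite set of values of $N$, and for each of them a set $\cA\subseteq\bS_N$ with $|\cA|\ge\delta|\bS_N|$. Put $f=\vartheta1_\cA$. Fix a non-principal ultrafilter on these $N$. Limits in $N$, and the phrase \emph{almost all $N$}, now refer to this ultrafilter.

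\subsection{The compact setting}

Apply Lemma \ref{Periodic} with $\eps=1,1/2,1/3,\ldots$. This produces countably many real sequences $\theta=(\theta^{(N)})$; let $\Theta$ be their $\Q$-span. For $k\in[d]$, consider the subspace of those $\theta$ for which there are $q,C\in\N$ with $\|q\theta^{(N)}\|\le CN^{-k}$ for almost all $N$. Let $\Theta_k$ be a complement to it in $\Theta$.

Let $\cK_k$ be the Pontryagin dual of the discrete group $\Theta_k$. This is a compact metrisable group, on which multiplication by any non-zero integer is an automorphism. For each $N$, we have a homomorphism
\[
\iota_k:\Z\to\cK_k,\qquad\iota_k(n)(\theta)=e(\theta^{(N)}n).
\]
Put $\cK=\prod_{k\le d}\cK_k$ and $\cK_\cD=\prod_{j\in\cD}\cK_{k_j}$. For $a\in\Z$ and $n\in\Z^m$, write
\[
\kappa(a)=(\iota_k(a^k))_{k\le d}\in\cK,\qquad\iota(n)=(\iota_{k_j}(n_j))_{j\in\cD}\in\cK_\cD.
\]
Define $\Lambda:\cK^Y\to\cK_\cD$ by $\Lambda(\kappa)_j=\sum_{i\in Y}c_{ji}\kappa_{i,k_j}$, so that
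\[
\iota(G(x))=\Lambda\bigl((\kappa(x_i))_{i\in Y}\bigr).
\]
By Lemma \ref{RegFacts}, for each $i\in Y$ the map $\Lambda$ has a continuous additive section whose $i$th coordinate vanishes. Therefore each coordinate is uniformly distributed under the Haar probability measure of any fibre of $\Lambda$.

Let $X=\prod_vX_v$, with product measure $\mu$.

\begin{lem}\label{Limit}
There is a bounded measurable $\tilde f:X\times\cK\to[0,\infty)$, with positive integral, such that
\[
\lim\E\,f(n)\Phi(n/N,n,\kappa(n))=\int_{X\times\cK}\tilde f\,\Phi
\]
for every continuous $\Phi$ on $[0,1]\times\prod_p\Z_p\times\cK$.
\end{lem}

\begin{proof}
The limit defines a measure of mass at least $\delta$. We must dominate it by a constant multiple of the product measure on $X\times\cK$. By Stone--Weierstrass, it suffices to test non-negative $\Phi$ for which $\Phi(n/N,n,\kappa(n))$ is a finite linear combination of phases
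\[
e(\xi n/N+an/q_0+\theta_1n+\cdots+\theta_dn^d)\qquad(\theta_k\in\Theta_k),
\]
with $q_0$ fixed. If some $\theta_k\ne0$, then the height tends to infinity. So \eqref{Weyl} shows that the integers equidistribute, which settles the case $\bS=\N$.

If $\bS=\bP$, let $W$ be the product of the primes dividing $q_0$. By Lemma \ref{Sieve},
\[
\lim\E\,f\Phi\ll\frac W{\varphi(W)}\lim\E\,\nu_W1_{(n,W)=1}\Phi=\frac W{\varphi(W)}\lim\E\,1_{(n,W)=1}\Phi=\int_{X\times\cK}\Phi.\qedhere
\]
\end{proof}

\subsection{A lower bound for the representation function}

For a finite set of places $\Sigma\ni\infty$, put $\Q_\Sigma=\prod_{v\in\Sigma}\Q_v$, with the maximum norm and the usual Haar measure. Let $\mu_\Sigma$ be the probability measure on $X_\Sigma=\prod_{v\in\Sigma}X_v$. For an integer $n$ of weight $k$, write
\[
\bar n=(n/N^k,n,\ldots,n)\in\Q_\Sigma.
\]
We apply this coordinatewise to vectors. Coordinates indexed by $j\in[m]$ have weight $k_j$, and all others have weight $1$.

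Call $x\in\Q_\Sigma^s$ \emph{generic} if $\partial G/\partial x_{Y\setminus\{i\}}$ has rank $m$ at $x$, for every $i\in Y$ and at every place in $\Sigma$.

\begin{prop}\label{Lower}
There exist a finite set of places $\Sigma\ni\infty$, a number $\delta_1>0$, subsets $\cA'\subseteq\cA$, open sets $O,O_0\subseteq\cK_\cD$ with $0\in O_0$, and a set $\cE\subseteq\Q_\Sigma^\times$, with the following properties.
\begin{enumerate}[(i)]
\item The set $\cE$ has positive measure and lies in the interior of $X_\Sigma$. Each of its points is a Lebesgue density point of it.
\item For continuous $\chi\ge0$, we have $\lim\E\,\vartheta(n)1_{\cA'}(n)\chi(\bar n)\ge\delta_1\int_\cE\chi\dd\mu_\Sigma$.
\item If $a\in\cA'$, then $\iota(G(a\one))+O_0+O_0\subseteq O$.
\item Let $x^*\in\cE^s$ be generic. Then there are $c>0$ and a neighbourhood $\Omega$ of $(x^*_S,G(x^*))$ such that, for almost all $N$,
\[
\cR(u,n)\ge c\qquad\text{whenever }(\bar u,\bar n)\in\Omega\text{ and }\iota(n)\in O.
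\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The combinatorial factor.} Let $C_0\ge1$ bound $\tilde f$. The map $\lambda\mapsto\tilde f(\lambda,\cdot)$ sends $\mu$ to a measure on the separable space $L^1(\cK)$. Let $f_0\ne0$ lie in its support, so that $0\le f_0\le C_0$. Define
\[
\Psi(\zeta)=\int_{\Lambda^{-1}(\zeta)}\prod_{i\in Y}f_0(\kappa_i)\qquad(\zeta\in\cK_\cD).
\]
This is continuous, since the coordinates are uniformly distributed on the fibres and translation is continuous in $L^1$. Moreover,
\[
\int_\cK f_0(\kappa)\Psi(\Lambda(\kappa\one))\dd\kappa=\int_{\ker\Lambda}\int_\cK f_0(\kappa)\prod_{i\in Y}f_0(\kappa+h_i)\dd\kappa\dd h>0,
\]
because the inner integral is continuous in $h$ and positive at $h=0$. Hence there are $c_0>0$ and a point $\kappa_0$ in the support of $f_0\dd\kappa$ such that
\[
\Lambda(\kappa_0\one)\in O:=\{\Psi>2c_0\}.
\]
Choose open sets $O'\ni\kappa_0$ and $O_0\ni0$ with $\Lambda(\kappa\one)+O_0+O_0\subseteq O$ for all $\kappa\in O'$. Put $\cA'=\{a\in\cA:\kappa(a)\in O'\}$. Then (iii) holds.

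Put $\delta_1=\frac12\int_{O'}f_0$ and $\eps_1=\min\{\delta_1,c_0/(8sC_0^s)\}$. The function
\[
w(\lambda)=\|\tilde f(\lambda,\cdot)-f_0\|_1
\]
is less than $\eps_1$ on a set of positive measure. Its conditional expectations $w_\Sigma$ on $X_\Sigma$ converge to it in $L^1$ as $\Sigma$ grows. We may therefore choose $\Sigma$, containing all primes up to $p_0$, so that $\{w_\Sigma<\eps_1\}$ has positive measure. By Lebesgue's density theorem, removing a null set leaves a set $\cE$ satisfying (i). As $O'$ is open, the limit in (ii) is at least
\[
\int_{X\times O'}\chi\tilde f\ge\int_\cE\chi\,(2\delta_1-w_\Sigma)\dd\mu_\Sigma,
\]
which proves (ii).

\emph{The places in $\Sigma$.} Let $x^*=(u^*,y^*)$ be as in (iv), and put $n^*=G(x^*)$. We claim that there exists $c_1>0$ such that
\begin{equation}\label{LocalFactor}
\int_{\cE^Y}\chi_\Sigma(G(u^*,y)-n^*)\dd\mu_\Sigma(y)\ge c_1
\end{equation}
for every probability density $\chi_\Sigma$ on $\Q_\Sigma^m$ supported sufficiently close to $0$.

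Let $i\in Y$. At each place, $G(u^*,y)$, $y_i$ and $|Y|-m-1$ further coordinates form an analytic coordinate system near $y^*$. Restrict the measure $\chi_\Sigma(G(u^*,y)-n^*)\dd y$ to the ball of small radius $\eta$ about $y^*$, and put $\sigma=\eta^{|\Sigma|}$. If the support of $\chi_\Sigma$ is small in terms of $\eta$, then this measure has mass $\gg\sigma^{|Y|-m}$, and its image under $y_i$ has density $O(\sigma^{|Y|-m-1})$. Since $y_i^*$ is a density point of $\cE$, the part with $y_i\notin\cE$ has mass $o(\sigma^{|Y|-m})$ as $\eta\to0$. Fixing a small $\eta$ proves the claim.

\emph{Combining the factors.} Take $\eps<c_0c_1/16$ with $1/\eps\in\N$. For $z\in\Z^m$, put
\[
\chi(z)=\chi_\Sigma(\bar z)\cdot q^m1_{q\mid z}\cdot\chi_\cK(\iota(z)).
\]
Here $\chi_\Sigma$ and $\chi_\cK$ are continuous probability densities supported near $0$, and $q$ has no prime factor in $\Sigma$. By the construction of the spaces $\Theta_k$, we can choose these so that, for almost all $N$, every $z$ with $\chi(z)\ne0$ satisfies the conditions of Lemma \ref{Periodic}. We also arrange that \eqref{LocalFactor} holds, and that $\Psi\ge c_0$ on $O+\operatorname{supp}\chi_\cK$.

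For $0\ne\theta\in\Theta_k$ and $a\in\Q$, we have $N^k\|\theta+a\|\to\infty$. Weyl's criterion thus gives $N^{-K}\sum_z\chi(z)\to1$. Averaging Lemma \ref{Periodic} against $\chi$, we obtain
\[
\cR(u,n)\ge\E_y\,\chi(G(u,y)-n)\prod_{i\in Y}f(y_i)-\eps-o(1).
\]
By Lemma \ref{Limit}, this average differs by $o(1)$ from
\[
\int_{(X\times\cK)^Y}\chi_\Sigma(G(\bar u,y)-\bar n)\;q^m1_{G(u,y)\equiv n\bmod q}\;\chi_\cK(\Lambda(\kappa)-\iota(n))\prod_{i\in Y}\tilde f(y_i,\kappa_i).
\]
The error is uniform for bounded $(\bar u,\bar n)$, because the test functions are bounded and equicontinuous.

Suppose that $\iota(n)\in O$. The probability measure $\chi_\cK(\Lambda(\kappa)-\iota(n))\dd\kappa$ has uniform marginals. Replacing each $\tilde f(y_i,\cdot)$ by $f_0$, we see that the product has integral at least $c_0-C_0^s\sum_iw(y_i)$ against it. Next, integrate over the places outside $\Sigma$. By Lemma \ref{Tail}, the result is at least
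\[
c_0/2-2C_0^s\sum_{i\in Y}w_\Sigma(y_i),
\]
which is at least $c_0/4$ when the $\Sigma$-component of $y$ lies in $\cE^Y$. We discard all other $y$, by positivity. By \eqref{LocalFactor} and the continuity of $\chi_\Sigma$, the whole integral is at least $c_0c_1/8$ for $(\bar u,\bar n)$ near $(u^*,n^*)$. This proves (iv).
\end{proof}

\section{Sampling along an arc}\label{S:Sampling}

We retain the data of Proposition \ref{Lower}, and we now assume (A). In particular, $\one\in\cV$.

\subsection{Two imported theorems}

The first is the finitary form of \cite[Theorem B]{BL}.

\begin{thm}[Bergelson--Leibman]\label{BL}
Let $\delta'>0$, and let $\pi_1,\ldots,\pi_l:\Z\to\Z^b$ be maps given by rational polynomials vanishing at $0$. There is a finite non-empty $\cC\subseteq\Z^b$ such that every subset of size at least $\delta'|\cC|$ contains $g+\pi_1(n),\ldots,g+\pi_l(n)$, for some $g\in\Z^b$ and $n\ne0$.
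\end{thm}

We shall also use the following consequence. For each $b$, there exists $j_0$ such that any $\zeta_1,\ldots,\zeta_b\in\cK_\cD$ satisfy
\begin{equation}\label{Recur}
j\zeta_1+j^2\zeta_2+\cdots+j^b\zeta_b\in O_0\qquad\text{for some }0<|j|\le j_0.
\end{equation}
To see this, partition $\cK_\cD$ into finitely many cells whose difference sets lie in $O_0$. Colour $a\in\Z^b$ by the cell containing $\sum a_i\zeta_i$, and apply the theorem to the maps $0$ and $(n,\ldots,n^b)$.

The second is the main theorem of \cite{GT10}, made unconditional by \cite{GT12b,GTZ}. We state it with a continuous weight, which is obtained by splitting into boxes and residue classes. It is elementary when $\bS=\N$.

Call linear forms $\psi_1,\ldots,\psi_l:\Z^b\to\Z$ \emph{admissible} if they are distinct and all take the value $1$ at a common integer point. Such forms are pairwise non-proportional. Let $\varpi_v$ be the density of the uniform measure on $X_v$ with respect to Haar measure, and put $\varpi=\prod_{v\in\Sigma}\varpi_v$.

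\begin{thm}[Green--Tao--Ziegler]\label{GTZ}
Let $\psi_1,\ldots,\psi_l$ be admissible, and put $\beta_p=\int_{\Z_p^b}\prod_j\varpi_p(\psi_j)$. Then $\mathfrak S=\prod_{p\notin\Sigma}\beta_p$ converges to a positive number. For any continuous, compactly supported $\chi$ on $(\R\times\prod_{p\in\Sigma}\Z_p)^b$,
\[
N^{-b}\sum_{x\in\Z^b}\chi(\bar x)\prod_{j\le l}\vartheta(\psi_j(x))\to\mathfrak S\int\chi\prod_{j\le l}\varpi(\psi_j).
\]
\end{thm}

\begin{cor}\label{Marginal}
Suppose further that $\chi$ is a probability density, supported where every $\psi_j$ lies in $X_\Sigma$. Let $\chi_1\dd\mu_\Sigma$ be the image of $\chi(x)\dd x$ under $\psi_1$. Choose $x\in\Z^b$ with probability proportional to $\chi(\bar x)\prod_j\vartheta(\psi_j(x))$. Then
\[
\Pr(\psi_1(x)\in\cA')=\E\,\vartheta(n)1_{\cA'}(n)\chi_1(\bar n)+o(1).
\]
\end{cor}

\begin{proof}
After a unimodular substitution, $x=(n,x')$ and $\psi_1(x)=n$. Write $\Pr(\psi_1(x)=n)=\vartheta(n)w(n)/N$. The system consisting of $n$, $\psi_j(n,x')$ and $\psi_j(n,x'')$, for $j\ge2$, is admissible. Its local factors are $\beta_p^2$. Indeed, if $\bS=\bP$, then scaling by units shows that $\int\prod_{j\ge2}\varpi_p(\psi_j(n,x'))\dd x'=\beta_p$ for every $n\in\Z_p^\times$.

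Theorem \ref{GTZ} now shows that $\E\,\vartheta w^2$, $\E\,\vartheta w\chi_1$ and $\E\,\vartheta\chi_1^2$ all tend to $\int\chi_1^2\dd\mu_\Sigma$. Thus $\E\,\vartheta|w-\chi_1|^2\to0$, and Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Arcs through the diagonal}

Since $B(F)\ge R+2$, the variety $\cV$ is a complete intersection which is regular in codimension one, and so it is normal. It is also a cone, and hence geometrically irreducible.

By Lemma \ref{RegFacts}, for each $i\in Y$ some $m\times m$ minor of $\partial G/\partial x_{Y\setminus\{i\}}$ does not vanish identically on $\cV$. Let $\Delta$ be the product of these minors. Then $\Delta$ is a form not vanishing identically on $\cV$, and $x$ is generic whenever $\Delta(x)\in\Q_\Sigma^\times$.

\begin{lem}\label{Arc}
For each place $v$, there is a convergent power series
\[
\xi_v(\tau)=\one+\tau w_{v,1}+\tau^2w_{v,2}+\cdots,
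\]
taking values in $\cV(\Q_v)$ for small $\tau$, such that $\Delta(\xi_v(\tau))$ vanishes to finite order $e_v$ at $0$.
\end{lem}

\begin{proof}
By resolution of singularities \cite{Hir}, there is a proper birational morphism from a smooth variety to $\cV$, defined over $\Q$, which is an isomorphism over the smooth locus. By (A) and properness, some $\Q_v$-point lies above $\one$. In local analytic coordinates at this point, $\Delta$ is a non-zero power series. Restrict to a line on which it remains non-zero.
\end{proof}

Note that $w_{v,a}\in\cU\otimes\Q_v$. Fix an integer $L\ge s$ such that $L\ge2e_v$ for all $v\in\Sigma$.

\subsection{A truncated polynomial ring}

Choose a basis of the lattice $\cU\cap\Z^s$. Let $Z_1,\ldots,Z_L$ be vectors whose coordinates in this basis are independent indeterminates, and write $Z_{a,i}$ for the $i$th standard coordinate of $Z_a$. Let $\cO$ be the ring of integer polynomials in these indeterminates, modulo all monomials of degree greater than $L$. Define
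\[
\gamma(n)=\one+nZ_1+\cdots+n^LZ_L\in\cO^s\qquad(n\in\Z),
\]
and let $\cG\le\cO^\times$ be generated by all of the coordinates $\gamma_i(n)$.

Filtering by degree shows that the elements of $\cO$ with constant term $1$ form a finitely generated abelian group. The logarithm embeds this group additively in $\cO\otimes\Q$, and $\log\gamma_i(n)$ is a polynomial in $n$ vanishing at $0$. Hence $\cG$ is free abelian of finite rank, and Theorem \ref{BL} applies to the maps $n\mapsto\gamma_i(jn)$.

Take $j_0$ as in \eqref{Recur}, with $b=dL$. We fix a finite non-empty $\cC\subseteq\cG$ such that every subset of size at least $\delta_1|\cC|/8$ contains a configuration
\begin{equation}\label{Pattern}
\{g\gamma_i(jn):i\le s,\ |j|\le j_0\}\qquad(g\in\cG,\ n\ne0).
\end{equation}
An \emph{edge} is a tuple $g\gamma(n)\in\cC^s$ with $g\in\cC$ and $n\ne0$. There are finitely many edges.

The next lemma is what prevents a logarithmic loss in the primes.

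\begin{lem}\label{Independent}
Let $g\in\cG$ and $n\ne0$. The elements $g\gamma_i(n)$, for $i\in S$, are distinct, and their $\Q$-span has dimension $\dim\cW$. This span contains no other element of $\cG$.
\end{lem}

\begin{proof}
We may assume that $g=1$. For a linear form $\psi$ on $\cU$, the element $\psi(\gamma(n))$ vanishes only if $\psi=0$. This gives the first two claims.

Now let $\psi$ be a linear form on $\cW$, viewed as one on $\cU$, with $\psi(\gamma(n))\in\cG$. Then $\psi(\one)=1$. Take logarithms, set $Z_2=\cdots=Z_L=0$, and compare terms of degree $L$. We find that $\psi(Z_1)^L$ is a linear combination of $Z_{1,1}^L,\ldots,Z_{1,s}^L$.

As $L\ge s$, the $L$th powers of $s+1$ pairwise non-proportional linear forms are independent, as one sees by restricting to a general plane. Thus $\psi$ is proportional, and hence equal, to a coordinate $x_i$ on $\cU$. Since $\psi$ does not involve $x_Y$, we have $i\in S$.
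\end{proof}

Write $\Hom$ for additive homomorphisms. Any $\rho\in\Hom(\cO,\Q_\Sigma)$ maps each edge, coordinatewise, into $\cU\otimes\Q_\Sigma$.

\begin{lem}\label{BasePoint}
There exists $\rho_0\in\Hom(\cO,\R\times\prod_{p\in\Sigma}\Z_p)$ such that $\rho_0(\cC)\subseteq\cE$ and the following holds. If $x$ is the image of an edge under $\rho_0$, then there is a generic $x^*\in\cE^s$ with
\begin{equation}\label{Match}
x^*_S=x_S,\qquad G(x^*)=\Gamma(x_S,G_\cJ(x)).
\end{equation}
\end{lem}

\begin{proof}
Fix $v\in\Sigma$ and a small non-zero $\tau\in\Q_v$. Let $\rho_\tau:\cO\to\Q_v$ evaluate the representative of degree at most $L$ at $Z_a=\tau^aw_{v,a}$. This is additive, and takes values in $\Z_p$ if $v=p$. For an edge $g\gamma(n)$, we have
\[
x:=\rho_\tau(g\gamma(n))=\rho_\tau(g)\xi_v(n\tau)+O(|\tau|^{L+1}),\qquad\rho_\tau(g)=1+O(|\tau|).
\]
The main term lies on the cone $\cV$. Therefore
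\[
G(x)-\Gamma(x_S,G_\cJ(x))\ll|\tau|^{L+1},\qquad|\Delta(x)|\asymp|\tau|^{e_v}.
\]
In particular, some $m\times m$ minor of $\partial G/\partial x_Y$ has size $\gg|\tau|^{e_v}$ at $x$. As $L+1>2e_v$, Hensel's lemma applies to the corresponding $m$ variables, or Newton's method if $v=\infty$. It produces a solution $x^*$ to \eqref{Match} with
\[
x^*-x\ll|\tau|^{L+1-e_v}=o(|\tau|^{e_v}).
\]
Hence $\Delta(x^*)\ne0$.

Do this at every $v\in\Sigma$, so that now $\tau\in\Q_\Sigma^\times$. As $\tau\to0$, the finitely many elements $\rho_\tau(g)$, for $g\in\cC$, and $x_i^*$, for all edges and all $i$, tend to $1$. Translation is continuous in $L^1(\Q_\Sigma^\times)$, and $\cE$ has positive measure. So, for small $\tau$, some $\lambda\in\cE$ multiplies all of these elements into $\cE$. By homogeneity, we may take $\rho_0=\lambda\rho_\tau$ and replace each $x^*$ by $\lambda x^*$.
\end{proof}

\section{Proof of the main theorem}\label{S:Proof}

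\subsection{Sufficiency}

Suppose that (A) holds and (B) fails. Then there are $\delta>0$ and a sequence of sets $\cA$, as in \S\ref{S:Compact}, for which $T(f)=o(N^{s-D})$. We use the data from the previous two sections.

Identify $\Hom(\cO,\Z)$ with $\Z^b$. The linear forms $\rho\mapsto\rho(g)$, for $g\in\cC$, are admissible, because they all equal $1$ at the map which extracts the constant term. Let $\eta>0$ be small. Let $\chi$ be a probability density proportional to a continuous function that lies between the indicators of the balls of radii $\eta$ and $2\eta$ about $\rho_0$. Choose $\rho\in\Hom(\cO,\Z)$ at random, with probability proportional to
\[
\chi(\bar\rho)\prod_{g\in\cC}\vartheta(\rho(g)).
\]

For $g\in\cC$, the image of $\chi$ under evaluation at $g$ has density $O(\eta^{-|\Sigma|})$, and is supported within $O(\eta)$ of the density point $\rho_0(g)$. For small $\eta$, it therefore gives $\cE$ mass at least $1/2$. By Corollary \ref{Marginal} and Proposition \ref{Lower}(ii), for almost all $N$,
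\[
\Pr(\rho(g)\in\cA')\ge\delta_1/4\qquad(g\in\cC).
\]
With probability at least $\delta_1/8$, then, at least $\delta_1|\cC|/8$ elements of $\cC$ are mapped into $\cA'$. In that event, $\rho$ maps a configuration \eqref{Pattern} into $\cA'$.

\emph{Extending an edge.} Given such $\rho$, $g$ and $n$, put $x(j)=\rho(g\gamma(jn))$. The vector
\[
\Gamma\bigl(x(j)_S,G_\cJ(x(j))\bigr)
\]
is an integer polynomial in $j$ of degree at most $dL$. Its value at $0$ is $G(a\one)$, where $a=\rho(g)\in\cA'$, because $x(0)=a\one\in\cV$. By \eqref{Recur}, there exists $0<|j|\le j_0$ such that $u=x(j)_S$ and $t^*=G_\cJ(x(j))$ satisfy
\[
\iota(\Gamma(u,t^*))\in\iota(G(a\one))+O_0.
\]

There are $\gg N^{K_\cJ}$ vectors $z\in\Z^\cJ$ with $|\bar z|\le\eta/j_0$. For each of them, \eqref{Recur} gives $0<|j'|\le j_0$ such that $t=t^*+j'z$ satisfies $\iota(\Gamma(u,t))\in\iota(\Gamma(u,t^*))+O_0$. Each $t$ arises at most $2j_0$ times. By Proposition \ref{Lower}(iii), we have found $\gg N^{K_\cJ}$ vectors $t$ with
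\[
|\bar t-\bar t^*|\le\eta,\qquad\iota(\Gamma(u,t))\in O.
\]

Let $x^*$ be the point attached to the edge $g\gamma(jn)$ by Lemma \ref{BasePoint}. By \eqref{Match} and homogeneity, $(\bar u,\overline{\Gamma(u,t)})$ lies within $O(\eta)$ of $(x^*_S,G(x^*))$. As there are finitely many edges, we may fix $\eta$ so small that Proposition \ref{Lower}(iv) always applies. Thus, for some $c>0$ and almost all $N$,
\begin{equation}\label{Good}
u\in\cW,\qquad f(u_i)=\vartheta_0\quad(i\in S),\qquad\sum_t\cR(u,\Gamma(u,t))\ge cN^{K_\cJ}.
\end{equation}

\emph{Counting the vectors $u$.} By the pigeonhole principle, there is a single edge $g\gamma(n)$ for which $u(\rho)=\rho(g\gamma(n))_S$ satisfies \eqref{Good} with probability $\gg1$. Let $\rho'$ be an independent copy of $\rho$, and put $\cC_0=\{g\gamma_i(n):i\in S\}$.

By Lemma \ref{Independent}, the condition $u(\rho)=u(\rho')$ defines a lattice of rank $2b-\dim\cW$. We claim that the $2|\cC|-|S|$ forms
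\[
\rho(g_1)\quad(g_1\in\cC),\qquad\rho'(g_2)\quad(g_2\in\cC\setminus\cC_0)
\]
are admissible on this lattice. They all equal $1$ when $\rho$ and $\rho'$ extract the constant term. If $\rho(g_1)=\rho'(g_2)$ identically, then taking $\rho=\rho'$ gives $g_1=g_2$. Taking $\rho=0$ then shows that $g_2$ lies in the span of $\cC_0$, contrary to Lemma \ref{Independent}. This proves the claim.

By Theorem \ref{GTZ}, each value of $\rho$ has probability $O(\vartheta_0^{|\cC|}N^{-b})$, and $O(\vartheta_0^{|S|-2|\cC|}N^{2b-\dim\cW})$ pairs in the lattice have non-zero probability. Hence
\[
\Pr(u(\rho)=u(\rho'))\ll\vartheta_0^{|S|}N^{-\dim\cW}.
\]
By Cauchy--Schwarz, there are $\gg\vartheta_0^{-|S|}N^{\dim\cW}$ distinct vectors $u$ satisfying \eqref{Good}. Now \eqref{Count} and Lemma \ref{Reg}(iv) yield
\[
T(f)\gg N^{|Y|-K+\dim\cW+K_\cJ}=N^{s-D}
\]
for almost all $N$. This contradiction proves that (A) implies (B).

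\subsection{Necessity and upper bounds}

Suppose that (A) fails at $v$. Then some neighbourhood of $\one$ in $\Q_v^s$ meets $\cV$ only within $\cV^*$. If $v=\infty$, take $\cA=\bS\cap[(1-\eta)N,N]$ with $\eta$ small. If $v=p$, take $\cA=\{n\in\bS_N:n\equiv1\bmod p^l\}$ with $l$ large. The relative density of $\cA$ is bounded below, and $\cA^s\cap\cV\subseteq\cV^*$. However, $\cV^*$ has only $O(N^{s-B_0})$ points in $[N]^s$, and $B_0>D$. So (B) fails.

Now assume (A), and let $S'$ be the union of $S$ with at most two further indices. Let $\cW'$ be the projection of $\cU$ to $\Q^{S'}$. Apply Proposition \ref{Restriction} for the integers on $[s]\setminus S'$, and sum over $t$ as in \eqref{Count}. Each point of $[N]^{S'}\cap\cW'$ extends to $O(N^{s-D-\dim\cW'})$ points of $[N]^s\cap\cV$. The coordinates are distinct non-zero forms on $\cW'$. Hence $O(N^{s-D-1})$ solutions have two equal coordinates, and $O(N^{s-D-1/2})$ have a coordinate at most $\sqrt N$.

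Finally, \eqref{Count}, the bound $\cR\ll1$, and Theorem \ref{GTZ} for the coordinates on $\cW\cap\Z^S$ give $T(\vartheta)\ll N^{s-D}$. Thus $|\bS_N^s\cap\cV|\ll|\bS_N|^sN^{-D}$, and the proof of Theorem \ref{Main} is complete.

\begin{proof}[Proof of Corollary \ref{Smooth}]
The cone $\cV^*$ meets the zero set of $R$ forms at most in the origin, so $B(F)\ge s-R\ge B_0$. If (i) holds, then $\one$ is a non-singular solution, and Theorem \ref{Main} gives (ii) and (iii). Clearly (iii) implies (iv).

Conversely, suppose that $F_j(\one)\ne0$, and choose a prime $p\nmid F_j(\one)$. No non-zero residue class modulo $p$ contains a solution, and the zero class contains only one prime. So (ii), (iii) and (iv) all fail.
\end{proof}

\end{document}
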